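\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage[T1]{fontenc}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\numberwithin{equation}{section}

\newcommand{\SL}{\mathrm{SL}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\cub}[2]{\left(\frac{#1}{#2}\right)_{\!3}}
\newcommand{\bn}{\mathbf n}
\newcommand{\ba}{\mathbf a}
\newcommand{\bk}{\mathbf k}
\newcommand{\step}[2]{\par\vskip 10pt\noindent
  $\underline{\text{\bf STEP #1}}${\bf : #2}\par\nobreak\vskip 5pt}

\begin{document}

\baselineskip=17pt

\title[A sub-Weyl bound for cubic Gauss sums]
{A sub-Weyl bound for the Dirichlet series of cubic Gauss sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

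\begin{abstract}
For a nonzero Eisenstein integer $\mu$, let $\psi(\mu,s)$ be Kubota's Dirichlet series, whose coefficients are the cubic Gauss sums $g_3(\mu,c)$. It has a functional equation of degree four but no Euler product, and its convexity bound on the critical line $\re(s)=1$ is $|s|^{1+\varepsilon}$. We solve the subconvexity problem for this series in the $t$-aspect by proving the bound $|s|^{\frac35+\varepsilon}$. This is stronger than the Weyl bound $|s|^{\frac23+\varepsilon}$. The proof finds $\psi(\mu,s)$ in the constant term of a theta function on $\SL(2,\mathbb R)$ attached to the symmetric cube, and expresses the norm of that theta function through class numbers of binary cubic forms.
\end{abstract}

\maketitle

\section{Introduction}

Let $\mathcal O_K$ be the ring of integers of $K=\mathbb Q(\sqrt{-3})$, and fix $0\ne\mu\in\mathcal O_K$. We study Kubota's Dirichlet series
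\[
 \psi(\mu,s):=\sum_{\substack{c\in\mathcal O_K\\ c\equiv1\ (\mathrm{mod}\ 3)}}
 \frac{g_3(\mu,c)}{N(c)^s},\qquad\quad \left(\re(s)>\tfrac32\right),
\]
where $g_3(\mu,c)$ is the cubic Gauss sum of Definition \ref{GaussSum}. These series are Fourier coefficients of the cubic metaplectic Eisenstein series \cite{Ku}, \cite{Pa1}. They are a basic tool in the study of Kummer's problem \cite{HBP}, \cite{DR} and of cubic $L$-functions \cite{DDDS}.

The functions $\zeta_K(3s-2)\psi(\mu,s)$ satisfy functional equations under $s\mapsto2-s$ with gamma factor $\Gamma(s-\frac13)\Gamma(s-\frac23)$. Thus the critical line is $\re(s)=1$, the analytic conductor at $1+it$ is $C\asymp(1+|t|)^4$, and the convexity bound is $(1+|t|)^{1+\varepsilon}$ (see \cite[Lemma 4]{HBP} and \cite[Lemma 6.3]{DDDS}). The subconvexity problem asks for an exponent smaller than $1$. Our principal theorem provides one.

\begin{theorem}\label{Main}
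Fix $\varepsilon>0$ and $0\ne\mu\in\mathcal O_K$. For all real $t$ we have
\[
 \psi(\mu,1+it)\;\ll_{\mu,\varepsilon}\;(1+|t|)^{\frac35+\varepsilon}.
\]
\end{theorem}

\begin{remark}
In terms of the conductor, this bound is $C^{\frac3{20}+\varepsilon}$. The exponent $\frac3{20}$ is smaller than the Weyl exponent $\frac16$. It is also smaller than the exponent $\frac{13}{84}$ which Bourgain \cite{Bou} obtained for the Riemann zeta function.
\end{remark}

The estimate behind Theorem \ref{Main} is a mean square bound on very short intervals (see Theorem \ref{HuaTheorem}). For Kubota's series it takes the following form.

\begin{theorem}\label{MeanSquare}
Fix $0\ne\mu\in\mathcal O_K$. For $T\ge2$ we have
\[
 \int\limits_T^{T+T^{1/5}}|\psi(\mu,1+it)|^2\,dt\;\ll_\mu\;T^{\frac65}(\log T)^2.
\]
\end{theorem}

We know of no earlier improvement on the convexity bound for $\psi(\mu,s)$ in the $t$-aspect. The closest analogue with an Euler product is the $L$-function of a cusp form for $\mathrm{PGL}(2)$ over an imaginary quadratic field, for which the convexity exponent is also $1$. There Petridis and Sarnak \cite{PS} obtained the exponent $\frac{159}{166}$, and Gao, Li and Qi \cite{GLQ} have recently reached the Weyl exponent $\frac23$. For series without an Euler product, subconvex bounds were proved by Blomer \cite{Bl} for a quadratic double Dirichlet series and by Hough and Lee \cite{HL} for Shintani's zeta functions.

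Our argument takes place over $\mathbb Q$. Patterson \cite{Pa2}, \cite{Pa3} related cubic Gauss sums to the rational exponential sums $\sum_{m \bmod n}e^{2\pi iAm^3/n}$. In \S\ref{GaussSection} we use such a relation to write every $\psi(\mu,s)$ in terms of Dirichlet series $Z(s)$ formed from these sums. We then work with the theta function $\Theta_\phi$ of Mao and Rallis \cite{MR}, which comes from the Weil representation of $\mathrm{Sp}(4)$ through the symmetric cube of $\SL(2)$. Mao \cite{Mao} has recently used a Whittaker coefficient of $\Theta_\phi$ to evaluate the first moment of cubic exponential sums with a fixed smooth weight. The unfolding in \S\ref{SpectralSection} is the constant term version of his computation. Our task is to let the test function $\phi$ vary with the height $T$ and to control the inner product $\langle\Theta_\phi,\Theta_\phi\rangle$ uniformly.

We examine this inner product in two ways. The spectral side, in \S\ref{SpectralSection}, shows that it dominates a mean square of $Z(s)$ over an interval of length about $T^{1/5}$. Here $\phi$ is a wave packet of length $L\asymp T^{3/10}$, placed at distance $M\asymp T^{1/2}$ from the origin. The general plan of bounding a period by the norm of a localized vector is due to Bernstein and Reznikov \cite{BR}; see also Nelson and Venkatesh \cite{NV}. To make $\Theta_\phi$ square integrable we apply the Casimir operator, as in Kudla and Rallis \cite{KR}.

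The new part of the proof is the geometric side, in \S\ref{GeometricSection}. We majorize $|\Theta_\phi|^2$ by a sum over integral binary cubic forms, and split this sum into orbits as in Shintani \cite{Sh}. Only negative discriminants $D$ with $|D|\ll L^4$ matter. The orbital integral of such a class oscillates in all three directions of $\SL(2,\mathbb R)$, and so it is $O(M^{-3/2}|D|^{-3/8})$. The classes therefore contribute $O(L^{5/2}M^{-3/2})$ in total, and we may take $L=M^{3/5}$. The singular forms are handled by a conservation law for the action of $\mathrm{SO}(2)$.

The two sides are combined in \S\ref{FinalSection}, where Theorems \ref{Main} and \ref{MeanSquare} are proved. We claim no uniformity in $\mu$, and we do not treat twists by the angular characters $(c/|c|)^k$. No cancellation between different discriminants is used, so we expect that the exponent $\frac35$ can be lowered further.

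\section{Basic notation}

We keep the conventions below in all later sections.

\begin{itemize}
\item $e(x):=e^{2\pi ix}$ and $s=\sigma+it$.
\item $N(c):=c\bar c$ is the norm on $K$, and $\zeta_K$ is the Dedekind zeta function.
\item $\cub ab$ is the cubic residue symbol. An element $c\in\mathcal O_K$ is \emph{primary} if $c\equiv1\pmod 3$.
\item $G:=\SL(2,\mathbb R)$, and $U$ is its upper triangular unipotent subgroup.
\item $\mathcal S$ is the Schwartz space of $\mathbb R^2$, with the $L^2$ norm $\|\cdot\|_2$.
\end{itemize}

\begin{definition}{\bf (Coordinates on $G$)}
For $\tau,\theta\in\mathbb R$ and $r>0$ put
\[
 \bn(\tau):=\begin{pmatrix}1&\tau\\0&1\end{pmatrix},\quad
 \ba(r):=\begin{pmatrix}r&0\\0&r^{-1}\end{pmatrix},\quad
 \bk(\theta):=\begin{pmatrix}\cos\theta&\sin\theta\\-\sin\theta&\cos\theta\end{pmatrix},
\]
and let $\bar\bn(\tau)$ be the transpose of $\bn(\tau)$. In the coordinates $g=\bn(\tau)\ba(r)\bk(\theta)$, Haar measure is $dg=r^{-3}\,d\tau\,dr\,d\theta$. The Siegel set
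\[
 \mathfrak S:=\left\{\bn(\tau)\ba(r)\bk(\theta)\;\middle|\;0\le\tau\le1,\ r\ge\tfrac12,\ 0\le\theta\le\pi\right\}
\]
covers $\SL(2,\mathbb Z)\backslash G$.
\end{definition}

\begin{definition}{\bf (Binary cubic forms)}
Let $V$ be the space of real forms
\[
 f(u,v)=a_0u^3+a_1u^2v+a_2uv^2+a_3v^3,
\]
with norm $\|f\|:=\max_j|a_j|$, and let $V_{\mathbb Z}$ be the lattice of forms with integer coefficients. Viewing $(u,v)$ as a column vector, we let $G$ act on the right by $f\mapsto f\circ g$. This action preserves
\[
 \disc f:=a_1^2a_2^2-4a_0a_2^3-4a_1^3a_3+18a_0a_1a_2a_3-27a_0^2a_3^2.
\]
For $D\ne0$, let $h(D)$ be the number of $\SL(2,\mathbb Z)$-classes in $V_{\mathbb Z}$ of discriminant $D$. We put $f_-:=u^3+v^3$, which has discriminant $-27$, and fix a form $f_+$ of discriminant $27$.
\end{definition}

\begin{proposition}{\bf (Orbits of binary cubic forms)}\label{Orbits}
The hypersurface $\disc f=\pm27$ is the $G$-orbit of $f_\pm$, and the stabilizer of $f_\pm$ is finite. Moreover,
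\[
 \sum_{0<|D|\le Q}h(D)\ll Q,\qquad\quad \int\limits_G\|f_\pm\circ g\|^{-10}\,dg<\infty.
\]
\end{proposition}

\begin{proof}
For all but the last assertion see \cite{Da}, \cite{Sh}. Write $g=k\,\ba(r)\,k'$ with $k,k'\in\mathrm{SO}(2)$ and $r\ge1$. The radial part of Haar measure is $O(r\,dr)$. The form $f_\pm\circ k$ has no repeated factor, so by compactness its coefficients satisfy $|a_0|+|a_1|\gg1$. Hence $\|f_\pm\circ g\|\gg r$, and the integral converges.
\end{proof}

\section{Cubic Gauss sums and the series $Z(s)$}\label{GaussSection}

\begin{definition}{\bf (The sums $g_3$ and $S$)}\label{GaussSum}
For $\mu\in\mathcal O_K$ and primary $c$, and for positive rational integers $A,n$, put
\[
 g_3(\mu,c):=\sum_{d\bmod c}\cub dc\,e\!\left(\mathrm{Tr}_{K/\mathbb Q}\frac{\mu d}{c}\right),
 \qquad
 S(A,n):=\sum_{m=1}^n e\!\left(\frac{Am^3}{n}\right).
\]
The substitution $m\mapsto-m$ shows that $S(A,n)$ is real.
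\end{definition}

We use the following standard facts (see \cite{HBP}). For coprime primary $a,b$ we have $\cub ab=\cub ba$. Conjugating both entries of the symbol conjugates its value. For primary $c,c_1,c_2$ and a primary prime $\varpi$,
\begin{align}
 g_3(\nu\mu,c)&=\overline{\cub\nu c}\,g_3(\mu,c)&&\text{if }(\nu,c)=1,\label{G1}\\
 g_3(\mu,c_1c_2)&=g_3(\mu,c_1)\,g_3(\mu c_1,c_2)&&\text{if }(c_1,c_2)=1,\label{G2}\\
 g_3(\mu,\varpi^k)&=0&&\text{if }k\ge\operatorname{ord}_\varpi(\mu)+2.\label{G3}
\end{align}
The next proposition is all that we need from the theory of metaplectic forms.

\begin{proposition}{\bf (Continuation of $\psi$)}\label{Continuation}
The function $\zeta_K(3s-2)\psi(\mu,s)$ continues meromorphically to $\mathbb C$. In the strip $\frac34\le\sigma\le\frac54$ it is holomorphic and $O_\mu\big((1+|t|)^{100}\big)$.
\end{proposition}

\begin{proof}
See \cite[Theorem 6.1]{Pa1} and \cite[Lemma 6.3 and (6.13)]{DDDS}.
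\end{proof}

\begin{definition}{\bf (The series $Z(s)$)}
For a positive integer $A$ and a periodic function $\chi:\mathbb Z\to\mathbb C$, put
\[
 Z(s)=Z(s;A,\chi):=\sum_{n=1}^\infty\frac{\chi(n)S(A,n)}{n^s},\qquad\quad(\sigma>2).
\]
\end{definition}

\begin{proposition}{\bf (Reduction to rational exponential sums)}\label{Reduction}
Let $0\ne\mu\in\mathcal O_K$, and let $\zeta_\mu$ be the Riemann zeta function with the Euler factors at the primes dividing $3N(\mu)$ removed. There are finitely many primary $b$, positive integers $A_b$ and Dirichlet characters $\chi_b$ such that
\[
 \boxed{\ \zeta_\mu(3s-2)\,\psi(\mu,s)=\sum_b\frac{g_3(\mu,b)}{N(b)^s}\,Z(s;A_b,\chi_b).\ }
\]
\end{proposition}

The proof rests on an identity of the kind used in \cite{Pa2}, \cite{Pa3}. We verify it in the form required here.

\begin{lemma}\label{HuaIdentity}
If $(n,3A)=1$, then
\[
 S(A,n)=\sum_{d^3N(c)=n}d^2\,g_3(A,c),
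\]
where $d$ runs over positive rational integers and $c$ over primary elements.
\end{lemma}

\begin{proof}
For coprime $n_1,n_2$, the Chinese remainder theorem gives
\[
 S(A,n_1n_2)=S(An_2^2,n_1)\,S(An_1^2,n_2).
\]
The right side of the lemma obeys the same rule. Indeed, let $n_j=d_j^3N(c_j)$. By \eqref{G1},
\[
 g_3(An_2^2,c_1)\,g_3(An_1^2,c_2)=\cub{c_2\bar c_2}{c_1}\cub{c_1\bar c_1}{c_2}g_3(A,c_1)\,g_3(A,c_2).
\]
Since $\cub{\bar c_2}{c_1}=\cub{c_1}{\bar c_2}=\overline{\cub{\bar c_1}{c_2}}$, the product of the two symbols is $\cub{c_1}{c_2}^2$. By \eqref{G1} and \eqref{G2}, the displayed expression equals $g_3(A,c_1c_2)$.

We may therefore assume that $n=p^k$. For $k\ge2$, the residues prime to $p$ contribute nothing to $S(A,p^k)$. Hence $S(A,p^2)=p$, and $S(A,p^{k+3})=p^2S(A,p^k)$ for $k\ge0$. By \eqref{G2} and \eqref{G3}, only squarefree $c$ occur on the right side, so that $N(c)\mid p^2$. The right side thus satisfies the same recursion, and only $k=1,2$ remain.

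Suppose that $p=\varpi\bar\varpi$ with $\varpi$ primary. The symbol $\cub{\bar\varpi}{\varpi}$ equals its own conjugate, so it is $1$. It follows that
\[
 g_3(A,\varpi)=\sum_{d=1}^p\cub d\varpi e\!\left(\frac{Ad(\varpi+\bar\varpi)}p\right)
 =\sum_{d=1}^p\cub d\varpi e\!\left(\frac{Ad}p\right).
\]
Thus $g_3(A,\varpi)$ and $g_3(A,\bar\varpi)$ are the Gauss sums of the two cubic characters modulo $p$. Their sum is $S(A,p)$. Their product, which is $g_3(A,p)$, equals $p$.

Suppose that $p\equiv2\pmod3$. Both sides vanish for $k=1$. For $k=2$ we must show that $g_3(A,-p)=p$. The cubic character of $\mathcal O_K/p\mathcal O_K=\mathbb F_{p^2}$ is trivial on $\mathbb F_p^\times$. It is therefore trivial on $\sqrt{-3}$, which spans the line of trace zero. In the Gauss sum this line contributes $p-1$, and each other $\mathbb F_p$-line contributes minus the value of the character on it. These other values add up to $-1$, so the total is $p$.
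\end{proof}

\begin{proof}[Proof of Proposition \ref{Reduction}]
By \eqref{G2},
\[
 \psi(\mu,s)=\sum_b\frac{g_3(\mu,b)}{N(b)^s}\sum_{\substack{c\ \mathrm{primary}\\ (c,3N(\mu))=1}}\frac{g_3(\mu b,c)}{N(c)^s},
\]
where $b$ runs over the primary elements composed of primes dividing $N(\mu)$. By \eqref{G2} and \eqref{G3}, only finitely many $b$ contribute.

Fix $b$, and put $\nu=\mu b$ and $A_b=N(\nu)^2$. Let $\chi_b(n)=\cub\nu n$ if $(n,3N(\mu))=1$, and $\chi_b(n)=0$ otherwise. By cubic reciprocity and its supplements, $\chi_b$ is a Dirichlet character. For primary $c$ prime to $3N(\mu)$,
\begin{align*}
 \chi_b(N(c))\,g_3(A_b,c)&=\cub\nu c\,\overline{\cub{\bar\nu}c}\,\cub{\nu\bar\nu}c\,g_3(1,c)\\
 &=\cub\nu c^2g_3(1,c)=g_3(\nu,c).
\end{align*}
Lemma \ref{HuaIdentity} now shows that $Z(s;A_b,\chi_b)$ is $\zeta_\mu(3s-2)$ times the inner sum above.
\end{proof}

In \S\S\ref{ThetaSection}--\ref{GeometricSection} we fix $A$ and a function $\chi$ of period $q$. Implied constants may depend on both.

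\section{The symmetric cube theta function}\label{ThetaSection}

\begin{definition}{\bf (Heisenberg operators)}
For $f\in V$ and $\phi\in\mathcal S$ put
\[
 \rho(f)\phi(x,y):=e\Big(a_2\big(y+\tfrac{a_1}6\big)-a_3\big(x+\tfrac{a_0}2\big)\Big)\,
 \phi\big(x+a_0,\;y+\tfrac{a_1}3\big).
\]
The one-parameter group $\tau\mapsto\rho(\tau f)$ has generator
\[
 \ell(f):=a_0\partial_x+\tfrac{a_1}3\partial_y+2\pi i(a_2y-a_3x).
\]
The matrix coefficient $\mathcal A_\phi(f):=\langle\rho(f)\phi,\phi\rangle$ is a Schwartz function on $V$.
\end{definition}

\begin{proposition}{\bf (The Weil representation and its theta function)}\label{Weil}
There is a unitary representation $\omega$ of $G$ on $L^2(\mathbb R^2)$, acting smoothly on $\mathcal S$, such that
\begin{align}
 \rho(f)\,\omega(g)&=\omega(g)\,\rho(f\circ g),\label{Intertwine}\\
 \omega(\bn(\tau))\phi(x,y)&=e\big(3\tau y^2+3\tau^2xy+\tau^3x^2\big)\,\phi(x,y+\tau x),\label{ActN}\\
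 \omega(\ba(r))\phi(x,y)&=r^2\phi(r^3x,ry).\label{ActA}
\end{align}
There is also a principal congruence subgroup $\Gamma\subset\SL(2,\mathbb Z)$, depending only on $A$ and $\chi$, such that for every $\phi\in\mathcal S$ the function
\[
 \Theta_\phi(g):=\sum_{n,m\in\mathbb Z}\chi(n)\,\big(\omega(g)\phi\big)\big(n\sqrt A,\;m\sqrt A\big)
\]
is left $\Gamma$-invariant.
\end{proposition}

\begin{proof}
This is the construction of \cite{MR}; a convenient account is \cite[\S\S2.2--2.3]{Mao}. The action on binary cubic forms embeds $\SL(2)$ in $\mathrm{Sp}(4)$. Over the adeles this embedding lifts to the metaplectic group, compatibly with the canonical lift of the rational points. By Weil's theorem \cite{We}, the resulting theta functions are left $\SL(2,\mathbb Q)$-invariant.

In the notation of \cite{Mao}, use the additive character whose real component is $e(-Ax)$, and rescale the two real variables by $\sqrt A$. At the finite places use the function $(n,m)\mapsto\chi(n)$ on $\widehat{\mathbb Z}^2$, extended by zero. It is fixed by an open compact subgroup, and this gives $\Gamma$.
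\end{proof}

The generators of $\omega(\bn(\tau))$, $\omega(\bar\bn(\tau))$ and $\omega(\ba(e^\tau))$ are
\begin{equation}\label{XYH}
 X=x\partial_y+6\pi iy^2,\qquad Y=3y\partial_x+\frac{i}{6\pi}\partial_y^2,\qquad H=3x\partial_x+y\partial_y+2.
\end{equation}
The formulas for $X$ and $H$ follow from \eqref{ActN} and \eqref{ActA}. The operator $Y$ is determined by the relation $[\ell(f),Y]=\ell(u\,\partial_vf)$, which comes from \eqref{Intertwine}, together with $[X,Y]=H$. The Casimir operator
\[
 \Omega:=H^2-2H+4XY
\]
commutes with every $\omega(g)$.

The next result is a form of a familiar identity for the Zak transform (see \cite[Chapters 7 and 8]{Gr}).

\begin{proposition}{\bf (A majorant of level one)}\label{Majorant}
Put $\kappa:=6q\sqrt A$ and
\[
 \mathcal K_\phi(g):=\sum_{f\in V_{\mathbb Z}}\mathcal A_\phi(\kappa f\circ g).
\]
This function is left $\SL(2,\mathbb Z)$-invariant and nonnegative. Uniformly in $\phi$ and $g$,
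\[
 |\Theta_\phi(g)|^2\;\ll\;\mathcal K_\phi(g)\;\le\;\bigg(\sum_{z\in\kappa^{-1}\mathbb Z^2}|\omega(g)\phi(z)|\bigg)^2.
\]
\end{proposition}

\begin{proof}
The invariance is clear. By \eqref{Intertwine} we have $\mathcal A_\phi(f\circ g)=\mathcal A_{\omega(g)\phi}(f)$, so we may take $g=1$. Consider the lattices
\[
 \Lambda_1:=\kappa\mathbb Z\times\tfrac\kappa3\mathbb Z\;\subset\;\sqrt A\,\mathbb Z^2\;\subset\;\Lambda_2:=\kappa^{-1}\mathbb Z^2.
\]
Let $f\in V_{\mathbb Z}$ and $\lambda=(\kappa a_0,\kappa a_1/3)\in\Lambda_1$. Since $6\mid\kappa^2$, at $z=(x,y)$ we have
\[
 \rho(\kappa f)\phi(z)=e(\kappa a_2y-\kappa a_3x)\,\phi(z+\lambda).
\]
For fixed $a_0,a_1$, Poisson summation therefore gives
\begin{equation}\label{Poisson}
 \sum_{a_2,a_3\in\mathbb Z}\mathcal A_\phi(\kappa f)=\kappa^{-2}\sum_{z\in\Lambda_2}\phi(z+\lambda)\,\overline{\phi(z)}.
\end{equation}
Summing over $\lambda$, we obtain
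\[
 \mathcal K_\phi(1)=\kappa^{-2}\sum_{\mathfrak c\in\Lambda_2/\Lambda_1}\Big|\sum_{z\in\mathfrak c}\phi(z)\Big|^2.
\]
This proves nonnegativity and the upper bound. The weight $\chi(n)$ is constant on each coset of $\Lambda_1$ in $\sqrt A\,\mathbb Z^2$, so the remaining inequality follows from Cauchy's inequality.
\end{proof}

\begin{definition}{\bf (Regularized functions)}
We call $\phi\in\mathcal S$ \emph{regularized} if $\big(\omega(g)\phi\big)(0,0)=0$ for every $g\in G$.
\end{definition}

\begin{proposition}{\bf (Regularization)}\label{Regularization}
For every $\phi\in\mathcal S$, the function $\Omega\phi$ is regularized. If $\phi$ is regularized, then $\Theta_\phi$ is bounded. In that case, for $E\in\{X,Y,H\}$, the function $E\phi$ is regularized and $\Theta_{E\phi}$ has mean zero on $\Gamma\backslash G$.
\end{proposition}

\begin{proof}
By \eqref{XYH}, every $\phi\in\mathcal S$ satisfies $X\phi(0,0)=0$ and $H\phi(0,0)=2\phi(0,0)$. Hence $\Omega\phi(0,0)=0$. Applying this to $\omega(g)\phi$ gives the first claim.

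Now let $\phi$ be regularized, and write $\phi_\theta:=\omega(\bk(\theta))\phi$. For $g=\bn(\tau)\ba(r)\bk(\theta)$,
\begin{equation}\label{Modulus}
 |\omega(g)\phi(x,y)|=r^2\,\big|\phi_\theta\big(r^3x,\;r(y+\tau x)\big)\big|.
\end{equation}
On $\mathfrak S$ this is $O_\phi\big((|x|+|y|)^{-3}\big)$ away from the origin, and it vanishes at the origin. By Proposition \ref{Majorant}, $\mathcal K_\phi$ is bounded on $\mathfrak S$, hence on $G$. So $\Theta_\phi$ is bounded.

Differentiating the identity $\big(\omega(g)\phi\big)(0,0)=0$ shows that $E\phi$ is regularized. Finally, $\Theta_{E\phi}$ is a bounded right derivative of $\Theta_\phi$. Its integral vanishes because the measure on $\Gamma\backslash G$ is finite and right invariant.
\end{proof}

\section{Wave packets}

Let $T$ be a sufficiently large parameter, and put
\[
 M:=\sqrt{T/2\pi},\qquad\quad L:=M^{3/5}.
\]

\begin{definition}{\bf (Wave packet)}\label{Packet}
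A \emph{wave packet} is a function
\[
 \phi(x,y)=L^{-\frac12}\,x^{-iT}\,\Phi\Big(\frac{x-M}L,\;y\Big),
\]
where $\Phi$ is smooth and supported in $[-1,1]^2$. The function $\Phi$ may depend on $T$ and on other parameters, but $\Phi$ and each of its partial derivatives must be bounded independently of them. Estimates for wave packets will depend on $\Phi$ only through these bounds. For example, $\|\phi\|_2\ll1$.
\end{definition}

\begin{lemma}{\bf (Operators preserving wave packets)}\label{Operators}
The operators $M^{-1}Y$ and $M^{-4}\Omega$ map wave packets to wave packets. Uniformly for $\|f\|\ll1$, so do the operators
\[
 M^{-1}\ell(f)\qquad\text{and}\qquad L^{-1}\big(\ell(f)+2\pi iM(a_0+a_3)\big).
\]
\end{lemma}

\begin{proof}
The operators $y$, $\partial_y$ and $(x-M)/L$ clearly preserve wave packets. Since $T=2\pi M^2$, the operator $(\partial_x+2\pi iM)/L$ replaces $\Phi(z,y)$ by
\[
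 \frac{2\pi iz}{1+Lz/M}\,\Phi+L^{-2}\,\partial_z\Phi,
\]
so it also preserves them. Hence so do $x/M$ and $\partial_x/M$. The lemma now follows from \eqref{XYH} and the formula for $\ell(f)$.
\end{proof}

\begin{definition}{\bf (The test functions)}\label{Test}
Fix a smooth function $w\ge0$, supported in $[-\frac12,\frac12]$, with integral $1$. Put
\[
 \phi^{(0)}(x,y):=L^{-\frac12}\,x^{-iT}\,w\Big(\frac{x-M}L\Big)\,w(y)\,e\Big(-\frac{y^3}x\Big),
\]
\[
 \phi^{(1)}:=M^{-8}\,\Omega^2\phi^{(0)},\qquad\quad \phi^{(2)}:=M^{-1}\,Y\phi^{(1)}.
\]
We write $\Theta_1$ and $\Theta_2$ for the theta functions of $\phi^{(1)}$ and $\phi^{(2)}$.
\end{definition}

\begin{remark}\label{TestRemark}
The function $\phi^{(0)}$ is a wave packet. By Lemma \ref{Operators} and Proposition \ref{Regularization}, both $\phi^{(1)}$ and $\phi^{(2)}$ are regularized wave packets. Each is a sum of functions $E\phi$ with $E\in\{X,Y,H\}$ and $\phi$ regularized. Hence $\Theta_1$ and $\Theta_2$ are bounded and have mean zero.
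\end{remark}

\section{Spectral side of the inner product}\label{SpectralSection}

Inner products of automorphic functions are taken in $L^2(\Gamma\backslash G)$.

\begin{theorem}{\bf (Spectral side)}\label{Spectral}
The function $Z(s)$ continues meromorphically to $\sigma>1$. It has no pole with $1<\sigma\le3$ and $|t-T|\le M/L$. Uniformly for $1<\sigma\le3$,
\[
 \boxed{\ \int\limits_{|t-T|\le M/L}|Z(\sigma+it)|^2\,dt\;\ll\;\frac{M^3}L\,\Big(\langle\Theta_1,\Theta_1\rangle+\langle\Theta_2,\Theta_2\rangle\Big).\ }
\]
\end{theorem}

Three propositions precede the proof. For a function $F$ on $\Gamma\backslash G$, we denote by $F^0$ its constant term, that is, its average over $(\Gamma\cap U)\backslash U$ on the left.

\begin{proposition}{\bf (Bounding a constant term)}\label{Bessel}
Let $F$ be a bounded continuous function of mean zero on $\Gamma\backslash G$. Then
\[
 \int\limits_{-\infty}^\infty\int\limits_0^\infty\big|F^0\big(\ba(r)\bar\bn(\tau)\big)\big|^2\,\frac{dr}{r^3}\,d\tau\;\ll_\Gamma\;\langle F,F\rangle.
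\]
\end{proposition}

\begin{proof}
Up to a constant, the left side is the squared norm of $F^0$ in $L^2(U\backslash G)$. For a right $\mathrm{SO}(2)$-finite function $p\in C_c^\infty(U\backslash G)$, form the Poincar\'e series
\[
 P_p(g):=\sum_{\gamma\in(\Gamma\cap U)\backslash\Gamma}p(\gamma g).
\]
We use its standard spectral expansion in Eisenstein series (see \cite{GJ} or \cite{Bor}). The scattering operator is unitary on the unitary axis. Since $\Gamma$ is a congruence subgroup, the residual spectrum consists of the constants. The inner product formula for $P_p$ therefore shows that its projection $P_p^\perp$ orthogonal to the constants satisfies
\[
 \langle P_p^\perp,P_p^\perp\rangle\;\ll_\Gamma\;\int\limits_{U\backslash G}|p|^2.
\]
By unfolding, $\int_{U\backslash G}F^0\,\bar p$ is a fixed multiple of $\langle F,P_p\rangle=\langle F,P_p^\perp\rangle$. The proposition follows from Cauchy's inequality and duality.
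\end{proof}

\begin{proposition}{\bf (Constant term of $\Theta_\phi$)}\label{ConstantTerm}
Let $\phi$ be smooth and compactly supported in the half-plane $x>0$, and put
\[
 R\phi(x):=\frac1x\int\limits_{-\infty}^\infty e\Big(\frac{y^3}x\Big)\phi(x,y)\,dy.
\]
Then
\[
 \Theta_\phi^0(\ba(r))=r^4\sum_{n=1}^\infty\chi(n)\,S(A,n)\,R\phi\big(r^3n\sqrt A\big).
\]
\end{proposition}

\begin{proof}
We argue as in \cite[Proposition 2.3]{Mao}. By \eqref{ActA},
\begin{equation}\label{RScale}
 R\big(\omega(\ba(r))\phi\big)(x)=r^4\,R\phi(r^3x),
\end{equation}
so we may take $r=1$. By \eqref{ActN},
\[
 \Theta_\phi(\bn(\tau))=\sum_{n\ge1}\sum_{m\in\mathbb Z}\chi(n)\,
 e\Big(\frac{A(m+\tau n)^3-Am^3}n\Big)\,\phi\big(n\sqrt A,\;(m+\tau n)\sqrt A\big).
\]
This has period $1$ in $\tau$. Integrate over $[0,1]$, sort $m$ by its residue modulo $n$, and substitute $y=(m+\tau n)\sqrt A$. Each residue class contributes $\chi(n)\,e(-Am^3/n)\,R\phi(n\sqrt A)$. Since $S(A,n)$ is real, the formula follows.
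\end{proof}

\begin{proposition}{\bf (The archimedean factor)}\label{Archimedean}
The entire function
\[
 \mathcal M(s):=\int\limits_0^\infty R\phi^{(1)}(x)\,x^{s-1}\,dx
\]
satisfies $|\mathcal M(s)|\gg L^{\frac12}M^{\sigma-2}$ for $1\le\sigma\le3$ and $|t-T|\le M/L$.
\end{proposition}

\begin{proof}
We have $e(y^3/x)\,X\phi=x\,\partial_y\big(e(y^3/x)\phi\big)$, so $RX=0$. By \eqref{RScale}, $RH=(3x\partial_x+4)R$. Applying $\Omega$ to $\phi$ therefore multiplies the Mellin transform of $R\phi$ by $(4-3s)(2-3s)$. It follows that
\[
 \mathcal M(s)=\frac{(4-3s)^2(2-3s)^2}{M^8}\;L^{\frac12}M^{s-2-iT}\int\limits_{-1/2}^{1/2}\Big(1+\frac{Lz}M\Big)^{s-2-iT}w(z)\,dz.
\]
In the stated range $|s|\asymp M^2$, so the first factor has modulus $\asymp1$. The power inside the integral has modulus $1+o(1)$, and its argument has absolute value at most $\frac12+o(1)$. Hence the integral has real part $\gg1$.
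\end{proof}

\begin{proof}[Proof of Theorem \ref{Spectral}]
Write $\mathcal N:=\langle\Theta_1,\Theta_1\rangle+\langle\Theta_2,\Theta_2\rangle$. Every $C^1$ function $F$ on $[0,1/M]$ satisfies
\[
 |F(0)|^2\le2M\int\limits_0^{1/M}\Big(|F(\tau)|^2+M^{-2}|F'(\tau)|^2\Big)\,d\tau.
\]
Apply this to $F(\tau)=\Theta_1^0(\ba(r)\bar\bn(\tau))$, whose derivative is $M\,\Theta_2^0(\ba(r)\bar\bn(\tau))$. By Remark \ref{TestRemark} and Proposition \ref{Bessel},
\[
 \int\limits_0^\infty\big|\Theta_1^0(\ba(r))\big|^2\,\frac{dr}{r^3}\;\ll\;M\mathcal N.
\]
Put $\varrho=r^3$ and $\mathcal T(\varrho):=r^{-1}\Theta_1^0(\ba(r))$. Then
\begin{equation}\label{L2Bound}
 \int\limits_0^\infty|\mathcal T(\varrho)|^2\,\frac{d\varrho}\varrho\;\ll\;M\mathcal N.
\end{equation}
By Proposition \ref{ConstantTerm}, $\mathcal T(\varrho)=0$ for $\varrho>2M$, and for $\sigma>2$,
\[
 \int\limits_0^{2M}\mathcal T(\varrho)\,\varrho^{s-1}\,\frac{d\varrho}\varrho=A^{-\frac s2}\,Z(s)\,\mathcal M(s).
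\]
By \eqref{L2Bound} and Cauchy's inequality, the left side is holomorphic for $\sigma>1$. Together with Proposition \ref{Archimedean}, this gives the continuation of $Z(s)$ and the statement about its poles. For $1<\sigma\le3$, Plancherel's theorem and \eqref{L2Bound} give
\[
 \int\limits_{-\infty}^\infty\big|Z(\sigma+it)\,\mathcal M(\sigma+it)\big|^2\,dt\;\ll\;M^{2\sigma-1}\mathcal N.
\]
We restrict to $|t-T|\le M/L$, where $|\mathcal M(s)|^2\gg LM^{2\sigma-4}$, and the theorem follows.
\end{proof}

\section{Geometric side of the inner product}\label{GeometricSection}

\begin{theorem}{\bf (Geometric side)}\label{Geometric}
Every regularized wave packet $\phi$ satisfies
\[
 \boxed{\ \langle\Theta_\phi,\Theta_\phi\rangle\ll1.\ }
\]
\end{theorem}

\begin{proof}
Write $\mathcal A=\mathcal A_\phi$. Split $\mathcal K_\phi=\mathcal K^{\rm ns}+\mathcal K^{\rm sing}$, where the first part is the sum over forms of nonzero discriminant and the second is the sum over forms of discriminant zero. Both parts are left $\SL(2,\mathbb Z)$-invariant. By Proposition \ref{Majorant}, it is enough to prove
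\begin{equation}\label{TwoBounds}
 \int\limits_{\SL(2,\mathbb Z)\backslash G}\mathcal K^{\rm ns}(g)\,dg\ll1,
 \qquad\quad
 \int\limits_{\mathfrak S}\big|\mathcal K^{\rm sing}(g)\big|\,dg\ll1.
\end{equation}
We do this in five steps. The first bound is reached in STEP 3 and the second in STEP 5.

\step{1}{The matrix coefficient decays away from the line $\mathbb Rf_-$.}

Shift the variables in the integral defining $\mathcal A(f)$ by $(a_0/2,\,a_1/6)$, and put $x=M+Lz$. With $\Phi$ as in Definition \ref{Packet}, we find
\begin{equation}\label{AFormula}
 \mathcal A(f)=\int\limits_{-1}^1e(-\varphi)\,\Psi\Big(z,\frac{a_0}L,a_1,a_2\Big)\,dz,
 \qquad
 \varphi:=a_3x+M^2\log\frac{x+a_0/2}{x-a_0/2},
\end{equation}
where
\[
 \Psi(z,\beta,a_1,a_2):=\int\limits_{-\infty}^\infty
 \Phi\big(z+\tfrac\beta2,\,y+\tfrac{a_1}6\big)\,\overline{\Phi\big(z-\tfrac\beta2,\,y-\tfrac{a_1}6\big)}\,e(a_2y)\,dy.
\]
The function $\Psi$ vanishes unless $|z|\le1$, $|\beta|\le2$ and $|a_1|\le6$. Integration by parts in $y$ shows that $\Psi$ and each of its partial derivatives are
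\begin{equation}\label{PsiDecay}
 \ll_B(1+|a_1|+|a_2|)^{-B}\qquad\text{for every }B>0.
\end{equation}

\begin{lemma}\label{Cone}
Let $\mathcal C\subset V$ be a fixed closed cone containing neither $f_-$ nor $-f_-$. For $T$ sufficiently large and $f\in\mathcal C$, we have $\mathcal A(f)\ll_B(1+\|f\|)^{-B}$.
\end{lemma}

\begin{proof}
By compactness, there is $\delta>0$ such that $|a_1|+|a_2|+|a_3-a_0|\ge2\delta\|f\|$ on $\mathcal C$. If $\|f\|\le1$, or if $|a_1|+|a_2|\ge\delta\|f\|$, the claim follows from \eqref{PsiDecay}.

Otherwise $|a_3-a_0|\ge\delta\|f\|$. We may assume that $|a_0|\le2L$, since $\mathcal A(f)=0$ if not. Now
\[
 \frac{\partial\varphi}{\partial z}=L(a_3-a_0)-La_0\Big(\frac{M^2}{x^2-a_0^2/4}-1\Big).
\]
The last bracket and all its $z$-derivatives are $O(L/M)$, and $L/M\to0$. Hence $|\partial_z\varphi|\gg L\|f\|$, while the higher derivatives of $\varphi$ are $O(L\|f\|)$. Repeated integration by parts gives $\mathcal A(f)\ll_B(L\|f\|)^{-B}$.
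\end{proof}

\step{2}{Stationary phase in the orbital integrals.}

For $\alpha\ge1$ put
\[
 I_\pm(\alpha):=\int\limits_G\mathcal A(\alpha f_\pm\circ g)\,dg.
\]

\begin{proposition}\label{Orbital}
We have $I_+(\alpha)\ll\alpha^{-10}$. We also have $I_-(\alpha)\ll\alpha^{-10}$ for $\alpha>4L$, and
\[
 I_-(\alpha)\ll\alpha^{-10}+(\alpha M)^{-\frac32}\qquad\text{for }1\le\alpha\le4L.
\]
\end{proposition}

\begin{proof}
The first bound follows from Proposition \ref{Orbits} and Lemma \ref{Cone}, applied to the cone $\disc f\ge0$.

Let $\Sigma$ be the hypersurface $\disc f=-27$. By Proposition \ref{Orbits}, the map $g\mapsto f_-\circ g$ is a finite covering of $\Sigma$, so it carries Haar measure to a smooth density. Near $f_-$, the points of $\Sigma$ have coefficients $\big(b,\xi,\eta,F(b,\xi,\eta)\big)$ for a smooth function $F$. The formula for the discriminant gives
\[
 F(b,\xi,\eta)=\frac1b+\frac{\xi\eta}{3b}+O\big(|\xi|^3+|\eta|^3\big).
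\]
By the Morse lemma with the parameter $b$, there are smooth coordinates $(b,p)=(b,p_1,p_2)$ on a neighborhood of $f_-$ in $\Sigma$ in which
\[
 F=\frac1b+p_1p_2,\qquad \xi(b,0)=\eta(b,0)=0,\qquad |\xi|+|\eta|\asymp|p|.
\]
We take the neighborhood so small that $\frac12\le b\le2$ on it. These coordinates do not depend on $T$ or $\alpha$.

Fix an even smooth function $\Xi$ on $\Sigma$ which equals $1$ near $\pm f_-$ and is compactly supported in the union of this neighborhood and its negative. The closed cone generated by the support of $1-\Xi$ does not contain $\pm f_-$. By Lemma \ref{Cone} and Proposition \ref{Orbits}, the part of $I_-(\alpha)$ with weight $1-\Xi$ is $O(\alpha^{-10})$.

Since $\mathcal A(-f)=\overline{\mathcal A(f)}$, it remains to treat the neighborhood of $f_-$. Its contribution vanishes unless $\alpha b\le2L$ for some $b\ge\frac12$, so assume that $\alpha\le4L$. Insert \eqref{AFormula} and fix $z$, so that $x\asymp M$ is also fixed. It suffices to bound
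\begin{equation}\label{Inner}
 \int\limits_{1/2}^2e\big(-\varphi_0(b)\big)\,W(b)\,db,
 \qquad
 \varphi_0(b):=\frac{\alpha x}b+M^2\log\frac{x+\alpha b/2}{x-\alpha b/2},
\end{equation}
where, for a fixed smooth compactly supported function $J$,
\[
 W(b):=\int\limits_{\mathbb R^2}e(-\alpha xp_1p_2)\,
 \Psi\Big(z,\frac{\alpha b}L,\alpha\xi(b,p),\alpha\eta(b,p)\Big)J(b,p)\,dp.
\]
Replacing $p$ by $p/\alpha$, we obtain
\[
 W(b)=\alpha^{-2}\int\limits_{\mathbb R^2}e\Big(-\frac x\alpha\,p_1p_2\Big)E_b(p)\,dp,
\]
where
\[
 E_b(p):=\Psi\Big(z,\frac{\alpha b}L,\;\alpha\xi\big(b,\tfrac p\alpha\big),\;\alpha\eta\big(b,\tfrac p\alpha\big)\Big)\,J\big(b,\tfrac p\alpha\big).
\]

The vector $\big(\alpha\xi(b,p/\alpha),\,\alpha\eta(b,p/\alpha)\big)$ has length $\asymp|p|$. Its $b$-derivative is $O(|p|)$, because $\xi$ and $\eta$ vanish at $p=0$. Any of its derivatives involving $p$ at least once is $O(1)$, because $\alpha\ge1$. Also $\alpha/L\le4$. By \eqref{PsiDecay}, the functions $E_b$ and $\partial_bE_b$ therefore lie in a bounded subset of $\mathcal S$ which is independent of $T$, $\alpha$, $z$ and $b$.

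Let $E$ lie in such a set, and let $\widehat E$ be its Fourier transform in the second variable. For $\lambda>0$,
\[
 \bigg|\int\limits_{\mathbb R^2}e(-\lambda p_1p_2)E(p)\,dp\bigg|
 =\bigg|\int\limits_{\mathbb R}\widehat E(p_1,\lambda p_1)\,dp_1\bigg|
 \ll\int\limits_{\mathbb R}\frac{dp_1}{1+\lambda^2p_1^2}\ll\frac1\lambda.
\]
Taking $\lambda=x/\alpha$ gives
\[
 |W(b)|+|W'(b)|\ll(\alpha M)^{-1}.
\]
Finally,
\[
 \varphi_0''(b)=\frac{2\alpha x}{b^3}+\frac{M^2\alpha^3bx}{2\,(x^2-\alpha^2b^2/4)^2}\;\gg\;\alpha M.
\]
By van der Corput's second derivative test and partial integration, the integral \eqref{Inner} is $O\big((\alpha M)^{-3/2}\big)$.
\end{proof}

\step{3}{Summation over the classes of nonzero discriminant.}

Let $f\in V_{\mathbb Z}$ have discriminant $D\ne0$. Then $\kappa f$ lies in the $G$-orbit of $\alpha_Df_\pm$, where $\pm$ is the sign of $D$ and $\alpha_D:=\kappa(|D|/27)^{1/4}\ge1$. We unfold the integral of $\mathcal K^{\rm ns}$ class by class. This is justified by Proposition \ref{Orbits}, since $\mathcal A$ is a Schwartz function. Each class contributes $I_\pm(\alpha_D)$ divided by the order of its stabilizer.

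By Propositions \ref{Orbital} and \ref{Orbits} and partial summation,
\begin{align*}
 \int\limits_{\SL(2,\mathbb Z)\backslash G}\mathcal K^{\rm ns}(g)\,dg
 &\;\ll\;\sum_{D\ne0}\frac{h(D)}{|D|^{5/2}}+M^{-\frac32}\sum_{0<-D\ll L^4}\frac{h(D)}{|D|^{3/8}}\\
 &\;\ll\;1+L^{\frac52}M^{-\frac32}.
\end{align*}
Since $L=M^{3/5}$, this is the first bound in \eqref{TwoBounds}.

\step{4}{Reduction of the singular forms to an integral on the line $x=0$.}

Let $g=\bn(\tau)\ba(r)\bk(\theta)\in\mathfrak S$. If $f\in V_{\mathbb Z}$ has $(a_0,a_1)\ne(0,0)$, then one of the first two coefficients of $f\circ\bn(\tau)$ is a nonzero integer. Hence $\|f\circ g\|\gg r$. We also have $\|f\circ g\|\gg r^{-3}\|f\|$, and together these give $\|f\circ g\|^4\gg\|f\|$. Apply Lemma \ref{Cone} to the cone $\disc f=0$ with $B=20$. The singular forms with $(a_0,a_1)\ne(0,0)$ then contribute $\ll\sum_{f\ne0}\|f\|^{-5}\ll1$ to $\mathcal K^{\rm sing}(g)$.

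All forms with $a_0=a_1=0$ are singular, and \eqref{Poisson} evaluates their sum. Recall that $\phi_\theta=\omega(\bk(\theta))\phi$. Using \eqref{Modulus}, we get $\mathcal K^{\rm sing}(g)=\mathcal B(g)+O(1)$ on $\mathfrak S$, where
\[
 \mathcal B(g):=\frac{r^4}{\kappa^2}\sum_{n,m\in\mathbb Z}
 \Big|\phi_\theta\Big(\frac{r^3n}\kappa,\;\frac{r(m+\tau n)}\kappa\Big)\Big|^2.
\]
The term $n=m=0$ vanishes because $\phi$ is regularized. Put $P_\theta(x):=\int|\phi_\theta(x,y)|^2\,dy$. Then
\[
 \int\limits_0^1\mathcal B(g)\,d\tau=\frac{r^3}\kappa\sum_{n\ne0}P_\theta\Big(\frac{r^3n}\kappa\Big)
 +\frac{r^4}{\kappa^2}\sum_{m\ne0}\Big|\phi_\theta\Big(0,\frac{rm}\kappa\Big)\Big|^2.
\]
We integrate against $r^{-3}\,dr$ over $r\ge\frac12$. In the first sum substitute $x=r^3n/\kappa$. The result is
\[
 \ll\int\limits_{-\infty}^\infty P_\theta(x)\,|x|^{-\frac23}\sum_{1\le n\le8\kappa|x|}n^{-\frac13}\,dx\;\ll\;\|\phi\|_2^2\;\ll\;1.
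\]
In the second sum substitute $y=rm/\kappa$. The result is at most $\zeta(2)\int|y|\,|\phi_\theta(0,y)|^2\,dy$. Since $\mathfrak S$ has finite volume, we conclude that
\begin{equation}\label{ToFlux}
 \int\limits_{\mathfrak S}\big|\mathcal K^{\rm sing}(g)\big|\,dg\;\ll\;1+\int\limits_0^\pi\int\limits_{-\infty}^\infty|y|\,|\phi_\theta(0,y)|^2\,dy\,d\theta.
\end{equation}

\step{5}{A conservation law bounds the remaining integral.}

We first treat the integral in \eqref{ToFlux} with $y$ in place of $|y|$. We have $\partial_\theta\phi_\theta=(X-Y)\phi_\theta$. The operators $X$ and $i\partial_y^2$ are skew-symmetric on each line $x=\text{constant}$. Therefore \eqref{XYH} gives
\[
 \frac d{d\theta}\iint\limits_{x>0}|\phi_\theta|^2\,dx\,dy
 =-3\iint\limits_{x>0}y\,\partial_x|\phi_\theta|^2\,dx\,dy
 =3\int\limits_{-\infty}^\infty y\,|\phi_\theta(0,y)|^2\,dy.
\]
Since $\omega$ is unitary, every interval $\mathcal I\subset[0,\pi]$ satisfies
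\begin{equation}\label{Flux}
 \bigg|\int\limits_{\mathcal I}\int\limits_{-\infty}^\infty y\,|\phi_\theta(0,y)|^2\,dy\,d\theta\bigg|\le\frac13\|\phi\|_2^2\ll1.
\end{equation}

To restore the absolute value, we locate the mass of $\phi_\theta$. Put
\[
 x_\theta:=M(\cos^3\theta-\sin^3\theta),\qquad y_\theta:=-M\sin\theta\cos\theta\,(\sin\theta+\cos\theta).
\]
These are the values of $M(a_0+a_3)$ at the forms $v^3\circ\bk(\theta)$ and $-uv^2\circ\bk(\theta)$. As operators, $x=-\ell(v^3)/2\pi i$, $y=\ell(uv^2)/2\pi i$ and $\partial_x=\ell(u^3)$. By \eqref{Intertwine} we have $\ell(f)\omega(g)=\omega(g)\ell(f\circ g)$.

Fix integers $j,k\ge0$. Repeated use of Lemma \ref{Operators} shows that
\[
 F:=(x-x_\theta)^j(y-y_\theta)^k\phi_\theta
\]
is $L^{j+k}\omega(\bk(\theta))$ applied to a wave packet, and that $\partial_xF$ is $ML^{j+k}\omega(\bk(\theta))$ applied to a wave packet. Both statements are uniform in $\theta$. The inequality $\int|F(0,y)|^2\,dy\le2\|F\|_2\|\partial_xF\|_2$ now gives
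\begin{equation}\label{Localize}
 x_\theta^{2j}\int\limits_{-\infty}^\infty(y-y_\theta)^{2k}\,|\phi_\theta(0,y)|^2\,dy\;\ll_{j,k}\;ML^{2j+2k}.
\end{equation}

The functions $x_\theta/M$ and $y_\theta/M$ have no common zero. So $[0,\pi]$ is a union of finitely many fixed intervals $\mathcal I$, on each of which either $|x_\theta|\gg M$ throughout or $|y_\theta|\gg M$ throughout.

\vskip 5pt
{\bf Case 1:} $|x_\theta|\gg M$ on $\mathcal I$. We have $|y|\ll M+(y-y_\theta)^2$. By \eqref{Localize} with $j=4$ and $k=0,1$,
\[
 \int\limits_{-\infty}^\infty|y|\,|\phi_\theta(0,y)|^2\,dy\;\ll\;M^3(L/M)^8=M^{-\frac15}.
\]

\vskip 5pt
{\bf Case 2:} $|y_\theta|\gg M$ on $\mathcal I$. Then $y_\theta$ has a constant sign $\pm$ on $\mathcal I$. If $y$ has the opposite sign, both $|y|$ and $|y_\theta|$ are at most $|y-y_\theta|$. Hence for all real $y$,
\[
 |y|\le\pm y+2\,|y_\theta|^{-7}(y-y_\theta)^8.
\]
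By \eqref{Flux}, the first term contributes $O(1)$ to the double integral over $\mathcal I$. By \eqref{Localize} with $j=0$ and $k=4$, the second contributes $O(M^{-6}L^8)=O(M^{-6/5})$.

\vskip 5pt
The right side of \eqref{ToFlux} is therefore $O(1)$. This is the second bound in \eqref{TwoBounds}, and Theorem \ref{Geometric} is proved.
\end{proof}

\section{From $Z(s)$ to $\psi(\mu,s)$}\label{FinalSection}

Comparing the two sides of the inner product yields the following estimate.

\begin{theorem}{\bf (Bounding $Z(s)$)}\label{HuaTheorem}
Let $A$ be a positive integer and let $\chi:\mathbb Z\to\mathbb C$ be periodic. Then $Z(s;A,\chi)$ continues meromorphically to $\sigma>1$. There is $T_0=T_0(A,\chi)$ such that for $|T|\ge T_0$ the function is holomorphic in the region $1<\sigma\le3$, $|t-T|\le\frac12|T|^{1/5}$, and
\begin{equation}\label{ZMean}
 \int\limits_{|t-T|\le\frac12|T|^{1/5}}|Z(\sigma+it;A,\chi)|^2\,dt\;\ll_{A,\chi}\;|T|^{\frac65}
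\end{equation}
uniformly for $1<\sigma\le3$. For $0<\delta\le1$ and $|T|\ge T_0$ we also have
\begin{equation}\label{ZPoint}
 Z(1+\delta+iT;A,\chi)\;\ll_{A,\chi}\;\delta^{-\frac12}\,|T|^{\frac35}.
\end{equation}
\end{theorem}

\begin{proof}
Since $S(A,n)$ is real, we have $\overline{Z(s;A,\chi)}=Z(\bar s;A,\bar\chi)$, so we may assume that $T>0$. By Remark \ref{TestRemark} and Theorem \ref{Geometric}, the two inner products in Theorem \ref{Spectral} are $O(1)$. Furthermore
\[
 M/L=(T/2\pi)^{\frac15}\ge\tfrac12T^{\frac15},\qquad\quad M^3/L=(T/2\pi)^{\frac65}.
\]
This proves the assertions up to \eqref{ZMean}. The value of $|Z|^2$ at $1+\delta+iT$ is at most its mean over the disc of radius $\delta/2$ about that point. By \eqref{ZMean}, this mean is $O(\delta^{-1}T^{6/5})$, which proves \eqref{ZPoint}.
\end{proof}

We recall the classical bounds $1/\zeta(s)\ll\log|t|$ and $1/\zeta_K(s)\ll_\varepsilon|t|^\varepsilon$, valid for $\sigma\ge1$ and $|t|\ge2$. Since $\zeta_K$ has no zero on the line $\sigma=1$, Proposition \ref{Continuation} shows that $\psi(\mu,s)$ is holomorphic on that line. It is therefore enough to prove Theorems \ref{Main} and \ref{MeanSquare} for large $|t|$ and $T$.

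\begin{proof}[Proof of Theorem \ref{MeanSquare}]
Apply \eqref{ZMean}, centered at $T+\frac12T^{1/5}$, to each series in Proposition \ref{Reduction}. With the bound for $1/\zeta$, we obtain
\[
 \int\limits_T^{T+T^{1/5}}|\psi(\mu,\sigma+it)|^2\,dt\;\ll_\mu\;T^{\frac65}(\log T)^2
\]
uniformly for $1<\sigma\le\frac54$. Letting $\sigma\to1$ gives the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Put $F(s):=\zeta_K(3s-2)\psi(\mu,s)$, and fix $0<\delta\le\frac14$. Proposition \ref{Reduction} and \eqref{ZPoint} give
\[
 F(1+\delta+it)\ll_{\mu,\delta}(1+|t|)^{\frac35}.
\]
By Proposition \ref{Continuation}, $F$ is holomorphic and $O_\mu\big((1+|t|)^{100}\big)$ in the strip $\frac34\le\sigma\le1+\delta$. The Phragm\'en--Lindel\"of principle in this strip yields
\[
 F(1+it)\ll_{\mu,\delta}(1+|t|)^{\frac35+400\delta}.
\]
We divide by $\zeta_K(1+3it)$ and take $\delta$ small in terms of $\varepsilon$.
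\end{proof}

\begin{thebibliography}{99}

\bibitem{BR} J. Bernstein and A. Reznikov, \emph{Subconvexity bounds for triple $L$-functions and representation theory}, Ann. of Math. (2) 172 (2010), 1679--1718.

\bibitem{Bl} V. Blomer, \emph{Subconvexity for a double Dirichlet series}, Compos. Math. 147 (2011), 355--374.

\bibitem{Bor} A. Borel, \emph{Automorphic Forms on $\SL_2(\mathbb R)$}, Cambridge Tracts in Math. 130, Cambridge Univ. Press, 1997.

\bibitem{Bou} J. Bourgain, \emph{Decoupling, exponential sums and the Riemann zeta function}, J. Amer. Math. Soc. 30 (2017), 205--224.

\bibitem{Da} H. Davenport, \emph{On the class-number of binary cubic forms I, II}, J. London Math. Soc. 26 (1951), 183--198.

\bibitem{DDDS} C. David, A. de Faveri, A. Dunn and J. Stucky, \emph{Non-vanishing for cubic Hecke $L$-functions}, arXiv:2410.03048.

\bibitem{DR} A. Dunn and M. Radziwi{\l}{\l}, \emph{Bias in cubic Gauss sums: Patterson's conjecture}, Ann. of Math. (2) 200 (2024), 967--1057.

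\bibitem{GLQ} Z. Gao, C. Li and Z. Qi, \emph{Hybrid Weyl subconvexity over imaginary quadratic fields}, arXiv:2608.05934.

\bibitem{GJ} S. Gelbart and H. Jacquet, \emph{Forms of $\mathrm{GL}(2)$ from the analytic point of view}, Proc. Sympos. Pure Math. 33, Part 1, Amer. Math. Soc., 1979, 213--251.

\bibitem{Gr} K. Gr\"ochenig, \emph{Foundations of Time-Frequency Analysis}, Birkh\"auser, 2001.

\bibitem{HBP} D. R. Heath-Brown and S. J. Patterson, \emph{The distribution of Kummer sums at prime arguments}, J. Reine Angew. Math. 310 (1979), 111--130.

\bibitem{HL} R. Hough and E. H. Lee, \emph{Subconvexity of Shintani's zeta function}, arXiv:2104.13558.

\bibitem{Ku} T. Kubota, \emph{On Automorphic Functions and the Reciprocity Law in a Number Field}, Kinokuniya, Tokyo, 1969.

\bibitem{KR} S. Kudla and S. Rallis, \emph{A regularized Siegel--Weil formula: the first term identity}, Ann. of Math. (2) 140 (1994), 1--80.

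\bibitem{Mao} Z. Mao, \emph{Cubic exponential sums over number fields: first moment and sign changes}, arXiv:2612.29720.

\bibitem{MR} Z. Mao and S. Rallis, \emph{On a cubic lifting}, Israel J. Math. 112 (1999), 301--325.

\bibitem{NV} P. D. Nelson and A. Venkatesh, \emph{The orbit method and analysis of automorphic forms}, Acta Math. 226 (2021), 1--209.

\bibitem{Pa1} S. J. Patterson, \emph{A cubic analogue of the theta series}, J. Reine Angew. Math. 296 (1977), 125--161.

\bibitem{Pa2} S. J. Patterson, \emph{On the distribution of certain Hua sums}, Asian J. Math. 4 (2000), 977--985.

\bibitem{Pa3} S. J. Patterson, \emph{The asymptotic distribution of exponential sums, II}, Experiment. Math. 14 (2005), 87--98.

\bibitem{PS} Y. Petridis and P. Sarnak, \emph{Quantum unique ergodicity for $\SL_2(\mathcal O)\backslash\mathbf H^3$ and estimates for $L$-functions}, J. Evol. Equ. 1 (2001), 277--290.

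\bibitem{Sh} T. Shintani, \emph{On Dirichlet series whose coefficients are class numbers of integral binary cubic forms}, J. Math. Soc. Japan 24 (1972), 132--188.

\bibitem{We} A. Weil, \emph{Sur certains groupes d'op\'erateurs unitaires}, Acta Math. 111 (1964), 143--211.

\end{thebibliography}

\end{document}
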